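# A Universal Amplification Law for Differential Privacy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose a statistical task can be solved from $s$ examples under weak privacy, namely item-level $(1,c/s)$-differential privacy. We show that it can then be solved under user-level $(\varepsilon,\delta)$-differential privacy by

$$O\left(\frac1\varepsilon\left(s\sqrt{\frac{\log s}{m}}+\Big(1+\frac sm\Big)\log\frac1\delta\right)\right)$$

users with $m$ examples each. A refined form of this bound is optimal up to the factor $\sqrt{\log s}$ in its first term, and optimal up to a constant when $m=1$. In particular, $\delta$ can be amplified at a cost linear in $s$; the previous generic bound was quadratic. We also give generic transformations for pure and for local privacy. Finally, under the quadratic residuosity assumption, no polynomial-time transformation achieves such savings in the central model.

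## 1. Introduction

A *statistical task* is a family of distributions $D$ on a set $\mathcal Z$, each with a set of valid answers in $\mathcal O$. Both sets are countable, and logarithms are natural. Each of $n$ users holds $m$ independent examples from $D$.

An algorithm $M$ is *user-level $(\varepsilon,\delta)$-DP* if
$$\Pr[M(x)\in E]\le e^\varepsilon\Pr[M(x')\in E]+\delta$$
for every event $E$ and all inputs $x,x'$ that differ in one user's data. *Item-level* DP is the case $m=1$. Privacy must hold on all inputs; only accuracy uses the distribution.

### Previous results

The best generic transformations we know of are the following.

- Bun et al. [2], building on [3], pass through replicability. From a weakly private algorithm with $s$ examples they obtain user-level privacy with $O(\log(1/\delta)/\varepsilon)$ users, provided each user has $\tilde\Omega(s^2)$ examples. This also amplifies $\delta$ at the item level, using $\tilde O(s^2)\log(1/\delta)/\varepsilon$ examples.

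- Ghazi et al. [1, Theorem 10] handle every $m$. They need $\tilde O(s/m+\log(1/\delta)/\varepsilon)$ users, starting from an $(\eta,\delta_0)$-DP algorithm with $\eta\approx\varepsilon^2/\sqrt{m\log^3(1/\delta)}$ and $\delta_0<\delta$. With subsampling, this turns a $(1,\delta_0)$-DP algorithm into one with $\tilde O\big(\varepsilon^{-1}(s\log^{3/2}(1/\delta)/\sqrt m+\log(1/\delta))\big)$ users. It does not amplify $\delta$.

The paper [1] asks whether $\eta\approx\varepsilon/\sqrt{m\log(1/\delta)}$ suffices, and asks for a transformation in the local model. It has no generic transformation for pure DP, and it suggests that no efficient transformation exists.

### New results

**Theorem 1 (amplification).** For every $\gamma\in(0,1)$ there is a constant $C$ with the following property. Let $A:\mathcal Z^s\to\mathcal O$ be item-level $(\eta,\delta_0)$-DP, with $\eta\le1$ and $s\delta_0\le1/C$. For $m\ge1$, $0<\varepsilon\le1$ and $\delta\ge0$, put

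$$\ell_0=\log\frac1{s\delta_0},\qquad \ell=\log\big(2+\min\{\varepsilon/\delta,|\mathcal O|\}\big),\qquad \Lambda^2=\min\{m,\log(e+s/\sqrt m)\}.$$

If $\ell<\infty$ and

$$n\ \ge\ \frac C\varepsilon\left(\Lambda\frac{\eta s}{\sqrt m}+\frac sm\Big(1+\frac\ell{\ell_0}\Big)+\ell\right),\tag{1}$$

then there is a user-level $(\varepsilon,\delta)$-DP algorithm $M$ on $n$ users such that, for every $D$, the laws of $M(D^{nm})$ and $A(D^s)$ are within total variation distance $\gamma$.

Here are three consequences.

1. **Linear amplification of $\delta$.** For $m=1$, $O(\varepsilon^{-1}(s+s\ell/\ell_0+\ell))$ examples suffice.
2. **The $1/\sqrt m$ term does not depend on the target $\delta$.** Apart from the additive $\ell/\varepsilon$, the cost of a smaller $\delta$ decays as $1/m$.
3. **Pure DP.** For $\delta_0=\delta=0$, $O(\varepsilon^{-1}(\Lambda\eta s/\sqrt m+s/m+\log(2+|\mathcal O|)))$ users suffice.

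**Theorem 2 (optimality).** Consider all tasks that some item-level $(1,\delta_0)$-DP algorithm solves with probability $0.9$ from $s$ examples. Let $n^*$ be the largest number of users that such a task requires for success probability $2/3$ under user-level $(\varepsilon,\delta)$-DP. There are absolute constants $c,C>0$ such that, if $C\le\ell_0\le s/C$, $\varepsilon\le1$ and $0<\delta\le\varepsilon(4s)^{-5}$, then with $\ell=\log(\varepsilon/\delta)$,

$$\frac c\varepsilon\left(\frac s{\sqrt m}+\frac{s\ell}{m\ell_0}+\ell\right)\le n^*\le\frac C\varepsilon\left(\Lambda\frac s{\sqrt m}+\frac{s\ell}{m\ell_0}+\ell\right).$$

In a *sequential $\varepsilon$-local protocol*, each user speaks once, by applying an $\varepsilon$-DP randomizer to all of its data. The randomizer may depend on public coins and earlier messages. Message alphabets are finite.

**Theorem 3 (local privacy).** Let $\Pi$ be a sequential $1$-local protocol with $s$ users, one example per user, and finite output set $\mathcal O$. For $m\ge2$ and $\varepsilon\le1$, there is a sequential $\varepsilon$-local protocol with $m$ examples per user and

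$$O_\gamma\Big(\varepsilon^{-2}\big((1+s/m)\log^3(2s/\varepsilon)+\log|\mathcal O|\big)\Big)$$

users whose output is within total variation distance $\gamma$ of that of $\Pi$, for every $D$.

So the generic saving in the local model is $m$ rather than $\sqrt m$. Both $s/(m\varepsilon^2)$ and $\log|\mathcal O|/\varepsilon^2$ are necessary in general.

**Theorem 4 (no efficient transformation).** Assume that quadratic residuosity modulo Blum integers is hard for polynomial-size circuits. There is a family of tasks, with size parameter $d$ and a random public key, such that:

- a polynomial-time item-level $(1,1/d)$-DP algorithm succeeds with probability $1-o(1)$ from $O(\sqrt{d\log d})$ examples;
- for every $m\le\mathrm{poly}(d)$, every polynomial-time user-level $(1,1/d)$-DP algorithm that succeeds with probability $2/3$ needs $\Omega(\sqrt d)$ users.

For these tasks Theorem 1 needs only $O(\log d)$ users when $m=d^2$.

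### What remains open

We do not know whether $\Lambda$ is necessary.

For constant $\varepsilon$, Theorem 1 answers the quantitative question of [1]. Taking $\eta=1/\sqrt{m\log(1/\delta)}$, $\delta_0=\delta^2$ and $\delta\le1/(Cs)$ gives $O(s/m+\log(1/\delta))$ users. For small $\varepsilon$, our term $s/m$ carries a factor $1/\varepsilon$. That question is therefore not fully settled there, and [1] can be better when the non-private sampling cost dominates.

## 2. Proof of Theorem 1

The mechanism runs $A$ on a subsample and then either releases or suppresses the answer. Lemma 5 shows that an answer can be released if deleting a few users would not make *that particular answer* much less likely. Lemmas 6–8 show that most answers have this property.

The difficulty is that the property must hold for exponentially many sets of users at once, while $\delta_0$ may be as large as $c/s$. We pay for $\delta_0$ only once, in Lemma 6, and then prove an exponential lower-tail bound that tolerates this error.

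Put $\beta=\gamma/5$ and $K=\lceil2\ell\rceil$.

### 2.1 The mechanism

Let $F$ be any randomized algorithm on finite lists of users, and write $F_o(y)=\Pr[F(y)=o]$. Let $y_{-S}$ be $y$ with the users in $S$ deleted, and define

$$L_o^k(y)=\min_{|S|\le k}e^{5|S|}F_o(y_{-S})\ \le\ F_o(y).$$

Call $(y,o)$ *stable* if $L_o^K(y)=F_o(y)$. The mechanism $M$ works as follows.

1. Keep each user independently with probability $q=\beta\varepsilon e^{-5}/8$, obtaining a list $y$.
2. Draw $o\sim F(y)$. Draw $k\in\{0,\dots,K\}$ with probability $w_k=2^k/(2^{K+1}-1)$.
3. Output $o$ with probability $(1-\beta)L_o^k(y)/F_o(y)$. Otherwise output $\perp$.

The use of deletions and a random radius is in the spirit of [1, 4, 5]. Here it is applied separately to each output probability.

**Lemma 5.** For every $F$, the mechanism $M$ is user-level $(\varepsilon/2,\,q2^{-K})$-DP.

*Proof.* Let $x,x'$ differ in user $i$. Let $y^-$ be the subsample of the other users, and let $y^+$ be $y^-$ with user $i$ of $x$ inserted. Restricting the minimum to sets that contain $i$ gives
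$$L_o^k(y^+)\le e^5L_o^{k-1}(y^-)\qquad(k\ge1).$$

The number $H_o=(1-\beta)\sum_kw_k\,\mathbb E L_o^k(y^-)$ is the same for $x$ and $x'$. Since $w_k=2w_{k-1}$,

$$\Pr[M(x)=o]\le(1+2qe^5)H_o+qw_0\,\mathbb EF_o(y^+),\qquad \Pr[M(x')=o]\ge(1-q)H_o.$$

We have $(1+2qe^5)/(1-q)\le\exp(4qe^5)\le e^{\varepsilon/2}$. The additive terms sum over $o$ to $qw_0\le q2^{-K}$.

Finally, the two probabilities of $\perp$ are at least $\beta$ and differ by at most $q$. Their ratio is at most $1+q/\beta\le e^{\varepsilon/2}$. ∎

### 2.2 The subsample, given the answer

By randomly permuting its input, we may assume that $A$ is symmetric.

We now fix $F$. It pools the examples of its users into a list $z=(z_1,\dots,z_N)$, draws a uniform sequence $T=(T_1,\dots,T_s)$ of distinct indices, and outputs $A(z_T)$. If $N<s$, it outputs a fixed answer.

Put $N_i=N-i+1$. Call a law $\sigma$ on such sequences *balanced* if, for every prefix $T_{<i}$ and every unused index $j$,

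$$\sigma(j\mid T_{<i})\in I_i:=[e^{-\eta}/N_i,\ e^{\eta}/N_i].$$

The next lemma is a version of the known connection between privacy and Santha–Vazirani sources [6].

**Lemma 6.** Fix $z$ with $N\ge s$, and let $\nu_o$ be the law of $T$ given the answer $o$. There are balanced laws $\sigma_o$ with $\mathbb E_o\,d_{TV}(\nu_o,\sigma_o)\le2s\delta_0$.

*Proof.* Fix a prefix $h$ of length $i-1$. Let $P_j$ be the law of $o$ given the prefix $(h,j)$, and let $\bar P$ be the average of $P_j$ over unused $j$.

Transposing $j$ and $j'$ couples the completions of $(h,j)$ and $(h,j')$ so that their index sets differ in at most one element. Hence $P_j$ and $P_{j'}$ are $(\eta,\delta_0)$-indistinguishable. By averaging, so are $P_j$ and $\bar P$.

By Bayes' rule, $\nu_o(j\mid h)=P_j(o)/(N_i\bar P(o))$. So the quantity $\Delta_o(h)=\sum_j\operatorname{dist}(\nu_o(j\mid h),I_i)$ satisfies

$$\sum_o\bar P(o)\Delta_o(h)=\frac1{N_i}\sum_{j,o}\Big[(P_j(o)-e^\eta\bar P(o))_++(e^{-\eta}\bar P(o)-P_j(o))_+\Big]\le2\delta_0.$$

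Clip the entries of $\nu_o(\cdot\mid h)$ to $I_i$. Then restore total mass one while staying in $I_i$, which is possible because $1/N_i\in I_i$. Each operation moves the vector by at most $\Delta_o(h)$ in $\ell_1$. Call the result $\sigma_o(\cdot\mid h)$. If $\nu_o(h)=0$, use the uniform vector.

Coupling the two laws step by step gives $d_{TV}(\nu_o,\sigma_o)\le\sum_i\mathbb E_{\nu_o}\Delta_o(T_{<i})$. Averaging over $o$ proves the lemma. ∎

### 2.3 A lower-tail inequality

**Lemma 7.** Let $s\le N/2$, $1\le r\le N/100$ and $t>0$. Put

$$p=\frac sN,\quad b=\log\frac Nr,\quad v=\min\{\sqrt{rt},r\},\quad \theta=16\eta pv,\quad \kappa=\frac{60pt}b.$$

Suppose that $\theta+1\le t$, and that $\nu$ is within total variation distance $e^{-\kappa}/8$ of a balanced law $\sigma$. For an $r$-subset $R\subseteq[N]$, define

$$Z(R)=\nu(T\cap R=\emptyset)\cdot\binom Nr\Big/\binom{N-s}r .$$

Then, for uniformly random $R$,
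$$\Pr\big[Z(R)<e^{-\theta-\kappa}/16\big]\le e^{-t}.$$

*Proof.* Let $\mathcal R$ be the event in question, and suppose that its probability $\mu_0$ exceeds $e^{-t}$. For a fixed sequence $T$, put
$$\mu_i=\Pr_R[\mathcal R\mid R\cap T_{\le i}=\emptyset].$$
Exchanging the order of summation gives

$$\mathbb E_R[Z(R)\mathbf 1_{\mathcal R}]=\mathbb E_{T\sim\nu}\,\mu_s.\tag{2}$$

We show that the right side is at least $\mu_0e^{-\theta-\kappa}/16$, contradicting the definition of $\mathcal R$.

*One step.* Call a prefix $T_{<i}$ *live* if $\mu_{i-1}\ge e^{-2t}$. Fix a live prefix and condition $R$ on avoiding it. For unused $j$, put

$$\rho=r/N_i\le1/50,\qquad \pi_j=\Pr[j\in R\mid\mathcal R],\qquad \xi_j=\frac{\pi_j-\rho}{1-\rho}.$$

Then $\sum_j\xi_j=0$, and Bayes' rule gives $\mu_i=\mu_{i-1}(1-\xi_{T_i})$.

The numbers $\pi_j/\rho$ have average one. Maclaurin's inequality therefore gives $\mathbb E\prod_{j\in R}(\pi_j/\rho)\le1$. By Jensen's inequality,

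$$\sum_j\pi_j\log\frac{\pi_j}\rho\le\log\mathbb E\Big[\prod_{j\in R}\frac{\pi_j}\rho\ \Big|\ \mathcal R\Big]\le\log\frac1{\mu_{i-1}}\le2t.\tag{3}$$

Apply Pinsker's inequality to $\pi/r$ and the uniform distribution. Together with the trivial bound $2r$, this gives $\sum_j|\pi_j-\rho|\le2v$.

Next, Taylor's formula gives

$$\phi(u):=u\log\frac u\rho-u+\rho=(u-\rho)^2\int_0^1\frac{(1-w)\,dw}{\rho+w(u-\rho)}.$$

The integral decreases in $u$, so $\phi(\pi_j)\ge\phi(1)\xi_j^2$. Also $\phi(1)\ge b-\log2-1\ge b/2$, and $\sum_j\phi(\pi_j)\le2t$ by (3). Thus

$$\sum_j|\xi_j|\le2.05\,v,\qquad \sum_j\xi_j^2\le4t/b.\tag{4}$$

*Tilting.* Write $\sigma_j=\sigma(j\mid T_{<i})$. Since $\sigma$ is balanced and $N_i\ge N/2$, we have $\sigma_j\le6/N$ and $|\sigma_j-1/N_i|\le3.5\eta/N$.

Put $c_i=\sum_j\sigma_j(1-\xi_j)$. By (4) and $\sum_j\xi_j=0$,

$$|c_i-1|\le8\eta v/N\le0.08,\qquad\text{so}\qquad c_i\ge e^{-16\eta v/N}.$$

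Define a law $\tau$ on sequences as follows. At a live prefix, set $\tau(j\mid T_{<i})=\sigma_j(1-\xi_j)/c_i$. At any other prefix, follow $\sigma$.

At a live prefix, the relative entropy of this step with respect to $\sigma$ is at most its $\chi^2$-divergence. By (4), that is $\operatorname{Var}_\sigma(\xi)/c_i^2\le30t/(Nb)$. The chain rule gives

$$\mathrm{KL}(\tau\,\|\,\sigma)\le\kappa/2.\tag{5}$$

*Conclusion.* Under $\tau$, the ratio $W_i=\sigma(T_{\le i})/\tau(T_{\le i})$ is a nonnegative supermartingale starting at one. So the event $\mathcal E=\{\max_iW_i\le2\}$, taken within the support of $\tau$, has $\tau(\mathcal E)\ge1/2$.

On $\mathcal E$, induction on $i$ shows that every prefix is live, because

$$\mu_i=\mu_0\,c_1\cdots c_i/W_i\ge\mu_0e^{-\theta}/2\ge e^{-2t}.$$

By data processing and (5), $\tau(\mathcal E)\log(1/\sigma(\mathcal E))\le\kappa/2+\log2$. Hence $\sigma(\mathcal E)\ge e^{-\kappa}/4$, and so $\nu(\mathcal E)\ge e^{-\kappa}/8$. The right side of (2) is therefore at least $\mu_0e^{-\theta-\kappa}/16$. ∎

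### 2.4 Most answers are stable

**Lemma 8.** There is a constant $C_1=C_1(\beta)$ with the following property. Suppose that $s\delta_0\le(\beta/16)^2$ and

$$g\ge C_1\left(\Lambda\frac{\eta s}{\sqrt m}+\frac sm\Big(1+\frac\ell{\ell_0}\Big)+\ell\right).$$

If $y$ consists of $g$ users drawn from $D^m$ and $o\sim F(y)$, then $(y,o)$ is stable with probability at least $1-2\beta$.

*Proof.* Generate $y$ by drawing $z\sim D^N$, where $N=gm$, and dealing its entries to the users by an independent uniform permutation. The law of $o$ depends only on $z$. So the permutation is still uniform given $(z,o)$.

By Lemma 6 and Markov's inequality, with probability at least $1-\beta$,
$$d_{TV}(\nu_o,\sigma_o)\le2s\delta_0/\beta\le e^{-\ell_0/2}/8 .$$
Fix such a pair $(z,o)$.

Fix a set $S$ of $k$ users, where $1\le k\le K\le g/100$. Their indices form a uniform set $R$ of size $r=km$. Conditioning a uniform $T$ on avoiding $R$ gives exactly the subsample used by $F(y_{-S})$. Thus, with $\nu=\nu_o$,

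$$F_o(y_{-S})/F_o(y)=Z(R).$$

Apply Lemma 7 with $b=\log(g/k)\ge4$ and $t=Bkb$, where $B=2+\log(2/\beta)$. For large $C_1$,

$$\kappa=\frac{60Bks}{gm}\le\min\{k,\ell_0/2\},\qquad \theta\le16\sqrt B\,k\,\frac{\eta s}{g\sqrt m}\sqrt{\min\{m,\log g\}}\le k.$$

The last inequality is immediate if $\Lambda^2=m$. Otherwise, put $u=\eta s/\sqrt m$. Then $g\ge C_1(u\sqrt{\log(e+u)}+\log2)$, so $u\sqrt{\log g}/g\to0$ uniformly in $u$ as $C_1\to\infty$.

The hypotheses of Lemma 7 now hold. Except with probability $e^{-t}$, we get $Z(R)\ge e^{-2k}/16\ge e^{-5k}$.

There are at most $(eg/k)^k\le e^{2kb}$ sets of $k$ users. A union bound gives total failure probability at most $\sum_{k\ge1}(\beta/2)^k\le\beta$. ∎

**Proof of Theorem 1.** Take $C$ large in (1). With probability at least $1-\beta$, the mechanism keeps at least $qn/2$ users, which is enough for Lemma 8. Given any such set of users, $o$ has exactly the law $A(D^s)$. A stable answer is released with probability $1-\beta$. So the output is within total variation distance $4\beta$ of $A(D^s)$.

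For privacy, note that $2^K\ge e^\ell$. If $\varepsilon/\delta\le|\mathcal O|$, then $q2^{-K}\le\delta$, and Lemma 5 finishes the proof.

Otherwise, $q2^{-K}\le\beta\varepsilon/(8(|\mathcal O|+1))$. With probability $\beta$, replace the output by a uniform element of $\mathcal O\cup\{\perp\}$. Every outcome now has probability at least $\beta/(|\mathcal O|+1)$. Its probabilities on neighboring inputs therefore have ratio at most $e^{\varepsilon/2}+\varepsilon/8\le e^\varepsilon$. This mechanism is $(\varepsilon,0)$-DP, and its total variation error is at most $5\beta=\gamma$. ∎

## 3. Lower bounds

We use the fingerprinting method [7, 8] in the following form.

**Lemma 9.** Let $X_1,\dots,X_n$ be the data of independent users. Let $\chi_i=\chi(X_i)\in\mathbb R^d$ have mean zero, with $\mathbb E\langle w,\chi_i\rangle^2\le V$ for all $w\in\{\pm1\}^d$. If $h\in\{\pm1\}^d$ is the output of a user-level $(\varepsilon,\delta)$-DP algorithm, where $\varepsilon\le1$ and $\delta\le\varepsilon/\sqrt d$, then

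$$\sum_i\mathbb E\langle h,\chi_i\rangle\le4\varepsilon n\sqrt V.$$

*Proof.* Averaging over $w$ gives $\mathbb E\|\chi_i\|_2^2\le V$, so $\mathbb E\|\chi_i\|_1\le\sqrt{dV}$.

Let $h'$ be the output after resampling user $i$, and put $Y'=\langle h',\chi_i\rangle$. Then $\mathbb EY'=0$ and $\mathbb E|Y'|\le\sqrt V$. Condition on all data and apply privacy to the positive and negative parts of $\langle\cdot,\chi_i\rangle$. This gives

$$\mathbb E\langle h,\chi_i\rangle\le\mathbb EY'+(e^\varepsilon-1)\mathbb E|Y'|+2\delta\,\mathbb E\|\chi_i\|_1\le4\varepsilon\sqrt V.\qquad∎$$

**Proposition 10.** Suppose a concept class shatters $d+1$ points. Let $\alpha$ be at most a small absolute constant, $\varepsilon\le1$ and $\delta\le\varepsilon/\sqrt d$. Any user-level $(\varepsilon,\delta)$-DP realizable PAC learner with error $\alpha$ and success probability $2/3$ needs $\Omega(d/(\varepsilon\sqrt{\alpha m}))$ users.

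*Proof.* Let $x_0,\dots,x_d$ be shattered, and put $a=12\cdot48^3\alpha\le1/2$. For $\theta\in[-1,1]^d$, let $D_\theta$ give mass $a\theta_j^2/d$ to $(x_j,\operatorname{sign}\theta_j)$ and the remaining mass to $(x_0,+1)$. This distribution is realizable.

Suppose that no $\theta_j$ is zero. Let $\chi_i$ be the gradient in $\theta$ of the log-likelihood of user $i$. It has mean zero, and for $w\in\{\pm1\}^d$,

$$\mathbb E\langle w,\chi_i\rangle^2=m\sum_{z\in\operatorname{supp}D_\theta}\frac{\langle w,\nabla D_\theta(z)\rangle^2}{D_\theta(z)}\le m(4a+8a^2)\le8am.$$

Let $h_j$ be the learner's label at $x_j$. The function $f_j(\theta)=\mathbb E_\theta h_j$ is continuously differentiable, and Lemma 9 gives

$$\sum_j\partial_jf_j=\sum_i\mathbb E\langle h,\chi_i\rangle\le4\varepsilon n\sqrt{8am}.\tag{6}$$

Now draw the $\theta_j$ independently with density $1-|u|$. Put $p_j(u)=\Pr[h_j\ne\operatorname{sign}u\mid\theta_j=u]$. Integration by parts gives
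$$\mathbb E\,\partial_jf_j=2-2\int_{-1}^1p_j(u)\,du.$$

We have $p_j\le1/3+p_j'$, where $p_j'$ counts only runs with error at most $\alpha$. By the definition of the error,

$$\frac1d\sum_j\int_{-1}^1(1-|u|)u^2p_j'(u)\,du\le\frac\alpha a.$$

The weight $(1-|u|)u^2$ is at least $48^{-3}$ outside a set of length $1/12$. Hence $\frac1d\sum_j\int p'_j\le1/6$, and so $\sum_j\mathbb E\,\partial_jf_j\ge d/3$. Comparing with (6) proves the claim. ∎

**Proof of Theorem 2.** The upper bound is Theorem 1. For the lower bound we give two tasks.

*The term $s/\sqrt m$.* The class of all functions on $d+1$ points can be learned to constant error under $(1,0)$-DP from $O(d)$ examples [9]. Take $d=\Theta(s)$ and apply Proposition 10.

*The other two terms.* Put $J=\lfloor s/(C_2\ell_0)\rfloor\ge1$, for a large constant $C_2$. Let $D$ be uniform on an unknown $J$-subset of $\mathbb N$. The task is to output a point of its support.

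Here is an item-level algorithm. Put $j=1+4\log(100/(J\delta_0))$. Give a point that occurs $k\ge1$ times the weight $J^{-1}\min\{1,e^{(k-j)/4}\}$, give $\perp$ the weight $1/100$, and sample in proportion to weight.

Changing one example changes each weight by a factor of at most $e^{1/4}$, except that a weight $\delta_0/100$ may appear or vanish. The total weight changes by a factor of at most $e^{1/4}+\delta_0\le e^{1/2}$. So the algorithm is $(1,\delta_0)$-DP.

Each support point has expected count at least $C_2\ell_0$, while $j\le1+4\ell_0+4\log(200C_2\ell_0)$. For large $C_2$, with probability $0.99$ at least half of the support points occur at least $j$ times. So the algorithm succeeds with probability at least $0.9$.

Now let $M$ be a successful user-level algorithm. Choose distinct $z_1,\dots,z_J,z'$ uniformly from $[U]$. Draw $x$ from the uniform distribution on $\{z_1,\dots,z_J\}$, and form $x'$ by replacing every $z_1$ with $z'$. By symmetry,
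$$\Pr[M(x)=z_1]\ge\frac2{3J},\qquad\Pr[M(x')=z_1]\le\frac1{U-J}.$$

The number of users holding $z_1$ is binomial, with mean at most $n\pi$ for $\pi=\min\{1,m/J\}$. By the Chernoff bound, it exceeds $t=6n\pi+\log_2(4J)$ with probability at most $2^{-t}\le1/(4J)$.

Apply group privacy and let $U\to\infty$. This gives $1/(4J)\le\delta e^{\varepsilon t}/\varepsilon$. Since $\ell\ge5\log(4J)$, it follows that $6\varepsilon n\pi\ge\ell/2$. Therefore

$$n\ge\frac{\ell}{12\varepsilon}\max\{1,J/m\}.\qquad∎$$

**Application to PAC learning.** Let $H$ be a finite class, put $L=2+\log|H|$, and suppose $m\ge\lceil1/\alpha\rceil$. As in [1, Section 4], run the exponential mechanism on $O(L)$ blocks of $\lceil1/\alpha\rceil$ examples, scoring a hypothesis by the number of blocks on which it errs. Treating blocks as items, Theorem 1 gives a realizable learner with

$$O\left(\frac{L\sqrt{\log L}}{\varepsilon\sqrt{\alpha m}}+\frac\ell\varepsilon\right)$$

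users. By Proposition 10, the first term is optimal up to logarithmic factors for every class with $\log|H|=\tilde O(\mathrm{VC}(H))$.

## 4. The local model: proof of Theorem 3

The new protocol generates a *hidden* transcript of $\Pi$, block by block. The server need not learn it, but each new user can reconstruct it from its own examples and the public record. The sampling step is a form of correlated sampling with Poisson processes (compare [3, 10]).

We use three published facts.

- **Shuffling [11].** Running $L$ adaptively chosen $1$-DP randomizers on a random permutation of $L$ records is $(O(\sqrt{\log(1/\delta)/L}),\delta)$-DP. It is also $1$-DP.
- **Subsampling [12].** Running an $(\eta,\delta)$-DP algorithm, with $\eta\le1$, on a random $p$-fraction of the records is $(2p\eta,p\delta)$-DP.
- **Generalization [1, Lemma 14].** Let $A$ be $(\eta,\delta)$-DP on $k$ records, with $\delta$ and $\eta\sqrt{k\log(1/\delta)}$ below a small constant. For independent $x,x'\sim D^k$,
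$$\mathbb E\sum_y\big(\Pr[A(x)=y]-e\Pr[A(x')=y]\big)_+=O(k\delta).$$

By discarding examples, assume $m\le2s$. Condition on the public coins of $\Pi$. Put $\zeta=(\varepsilon/2s)^{C_3}$ and $h=\log(1/\zeta)$, where $C_3=C_3(\gamma)$ is large.

Split $\Pi$ into blocks of at most $L=\max\{1,\lfloor cm/h^2\rfloor\}$ rounds, for a small constant $c$. There are $B=O(1+h^2s/m)$ blocks. In Steps 1 and 2, assume that users know the hidden transcript of the earlier blocks. Let $P$ be the conditional law, under $D$, of the next block's transcript.

**Step 1: estimating probabilities.** A user splits its data into two parts of size $\lfloor m/2\rfloor$. For each part it computes $\hat P(y)$, the probability that the block produces $y$ when run on a random sequence of distinct examples from that part. Then $\mathbb E\hat P(y)=P(y)$. We claim that

$$\mathbb E_{y\sim P}\,\mathbb E\operatorname{dist}\big(\hat P(y)/P(y),[1/e,e]\big)\le\zeta/4 .$$

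If $L=1$, the distance is zero. Otherwise, by shuffling and subsampling, drawing from $\hat P$ is $(O(\sqrt{Lh}/m),\,c\zeta/m)$-DP in the examples. The claim follows from the generalization fact and Jensen's inequality.

Let $G(y)$ be the product of the two independent estimates. Since $e^2<8$ and $1+e<4$,

$$\mathbb EG(y)=P(y)^2,\qquad\mathbb E_{y\sim P}\,\mathbb E\operatorname{dist}\big(G(y)/P(y)^2,[1/8,8]\big)\le\zeta.\tag{7}$$

If $P(y)=0$, then $G(y)=0$ almost surely, and we ignore such $y$.

**Step 2: one trial.** Publicly draw, for each $y$, an independent rate-one Poisson process on $(0,\infty)$. A point $t$ with label $y$ has *true score* $P(y)^2/t^2$. A user estimates this score by $G(y)/t^2$.

The rescaled points $t/P(y)$ together form a rate-one Poisson process. Their labels are independent draws from $P$, independent of the positions.

Order the true scores as $v_1>v_2>\cdots$, with labels $y_i$ and estimates $\hat v_i$. Put

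$$V=\sum_iv_i,\qquad Q=V-\max_iv_i.$$

Let $\tilde v_i$ be $\hat v_i$ clipped to $[v_i/8,8v_i]$. Define $\hat V,\hat Q$ and $\tilde V,\tilde Q$ by the same formulas as $V,Q$, and put $\Xi=\sum_i|\hat v_i-\tilde v_i|$. For $W\in\{V,Q\}$,

$$W/8\le\tilde W\le8W,\qquad|\hat W-\tilde W|\le\Xi.\tag{8}$$

Let $\omega$ be the mean of $\Xi$ over a user's data, with the processes fixed. By (7), $\mathbb E[\omega\mid(v_i)]\le\zeta V$.

Also $\Pr[V>\zeta^{-1/2}]\le2\zeta^{1/4}$. Indeed, a rescaled point lies below $\zeta^{1/4}$ with probability at most $\zeta^{1/4}$, and the remaining points have expected total score $\zeta^{-1/4}$. So, except with probability $3\zeta^{1/4}$, we have $\omega\le\zeta^{1/4}$. Call such a trial *regular*.

To *test $W$ at level $a$*, take $n_0=O(h/\varepsilon^2)$ new users. Each sends one bit with mean

$$\frac12+\frac\varepsilon4\cdot\frac{\min\{\hat W,128a\}}{128a}.$$

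This is $\varepsilon$-DP on all inputs. Except with probability $\zeta$, the bits estimate $\mu=\mathbb E\min\{\hat W,128a\}$ to within $a/4$. Declare $W$ *high* if the estimate is at least $a$.

Accept the trial if $V$ is high at level $10^4$ and $Q$ is not high at level $1$. The hidden block is then $y_1$.

In a regular trial, (8) and $\mathbb E\hat v_i=v_i$ give the following.

- If $W>16a$, then $\mu\ge2a-\omega$. So $W$ is high except with probability $\zeta$.
- If $W=V\le16a$, then $|\mu-V|\le2\omega$.
- If $W=Q\le16$ and $V\ge5000$, then $\tilde v_1\ge623$ and every other $\tilde v_i\le128$. Hence $\tilde Q=\sum_{i\ge2}\tilde v_i$ and $|\mu-Q|\le2\omega$.

Define $\psi(V,Q)=0$ if $V<5000$ or $Q>16$. Otherwise let $\psi(V,Q)$ be the acceptance probability when the two means $\mu$ are exactly $\min\{V,16\cdot10^4\}$ and $Q$. By the three facts above, a regular trial is accepted with probability $\psi(V,Q)\pm O(n_0\zeta^{1/4})$.

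Since $\psi$ does not depend on the labels, accepting with probability exactly $\psi$ would give $y_1\sim P$. Moreover, $\mathbb E\psi$ is bounded below by an absolute constant, because $\psi\ge1/2$ when $V>2\cdot10^4$ and $Q<1/2$.

A later user decodes the block as the label of its highest estimated score. In a regular trial with $\psi>0$, this is correct whenever $\Xi<1$. So decoding fails with probability at most $\zeta^{1/4}$.

**Step 3: the whole protocol.** For each block, repeat trials until one is accepted. Each new user decodes all earlier blocks in order. Abort after $O(B/\gamma)$ trials in total. This phase uses $n_1=O_\gamma(Bh/\varepsilon^2)$ users.

Compare this with an ideal execution, in which users are told the hidden transcript and trials are accepted with probability $\psi$. Without the abort, the ideal execution produces exactly the transcript law of $\Pi$. By Markov's inequality, it aborts with probability at most $\gamma/3$.

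Couple the two executions until the first irregular trial, decoding error, or differing acceptance decision. Each new user's data is independent of the past, so the coupling fails with probability $O(sn_1\zeta^{1/4})$. This is at most $\gamma/3$ for large $C_3$.

It remains to announce the output. Use a binary code of length $O(\log|\mathcal O|)$ and constant relative distance. For each position, $O_\gamma(\varepsilon^{-2})$ new users decode the transcript, compute the output, and send that bit of its codeword by randomized response. Including decoding errors, each bit is recovered incorrectly with an arbitrarily small constant probability. By Markov's inequality, the output is recovered except with probability $\gamma/3$. ∎

**Tightness.** In a sequential $\varepsilon$-local protocol, the relative entropy between two transcript laws is $O(n\varepsilon^2)$ times the squared total variation distance between the users' data laws [13]. Distinguishing coins of bias $\frac12\pm C/\sqrt s$ is possible with $s$ single-example users, and by this inequality needs $\Omega(s/(m\varepsilon^2))$ users with $m$ examples each. With Fano's inequality, identifying a point mass on $\mathcal O$ needs $\Omega(\log|\mathcal O|/\varepsilon^2)$ users for every $m$.

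## 5. Computational hardness: proof of Theorem 4

We combine rerandomizable encryption, used in [2] to separate privacy from replicability, with the use of one key per coordinate from traitor tracing [14].

**The task.** The public key consists of independent random $d$-bit Blum integers $N_1,\dots,N_d$. Every residue modulo $N_j$ with Jacobi symbol $1$ equals $b$ times a square, for a unique *plaintext* $b\in\{\pm1\}$. Multiplying by a random square gives a uniform encryption of the same plaintext. Under our assumption, this encryption is semantically secure [15].

Examples and answers are $d$-tuples of such residues. For $v\in\{\pm1\}^d$, let $D_v$ be the distribution of fresh coordinatewise encryptions of $v$. An answer is valid if its plaintext agrees with $v$ in at least $0.9d$ coordinates.

**The item-level algorithm.** Treat the coordinates independently. With probability $0.1$, encrypt a random sign. Otherwise, rerandomize that coordinate of a uniformly random example. The answer is valid with probability $1-o(1)$.

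In each coordinate, both plaintexts have probability at least $0.05$. Changing one example changes these probabilities by at most $0.9/s$, so each coordinate is $(18/s)$-DP. Advanced composition [16] gives $(1,1/d)$-DP with $s=O(\sqrt{d\log d})$.

**The lower bound.** Let $M$ be a successful polynomial-time user-level algorithm. Given $X\in\{\pm1\}^{n\times d}$, generate keys, give user $i$ a list of $m$ fresh encryptions of row $i$, run $M$, and decrypt its answer to $h\in\{\pm1\}^d$. This procedure is $(1,1/d)$-DP in the rows of $X$.

Draw $\varphi$ uniformly from $[-\pi/2,\pi/2]^d$. Let the entries $X_{ij}$ be independent with means $\sin\varphi_j$, and put $f_j(\varphi)=\mathbb E_\varphi h_j$.

Given $\varphi$, the log-likelihood derivatives $\chi_{ij}=(X_{ij}-\sin\varphi_j)/\cos\varphi_j$ are independent, with mean zero and variance one. Lemma 9 gives

$$\sum_j\mathbb E\,\partial_jf_j\le4n\sqrt d.\tag{9}$$

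On the other hand,
$$\mathbb E\,\partial_jf_j=\frac1\pi\,\mathbb E\big[f_j|_{\varphi_j=\pi/2}-f_j|_{\varphi_j=-\pi/2}\big].$$

At both endpoints, column $j$ is constant. Computing $h_j$ requires only the factors of $N_j$. By semantic security under the other keys, replacing every other column by an independent random constant column changes $\mathbb Eh_j$ negligibly.

After this replacement, the input is drawn from $D_v$ for some $v$. So, up to a negligible term, the left side of (9) equals $\frac2\pi\mathbb E\langle v,h\rangle$, where $v$ is uniform and $M$ runs on $D_v$. Success with probability $2/3$ gives

$$\mathbb E\langle v,h\rangle\ge\Big(\frac23\cdot0.8-\frac13\Big)d=\frac d5.$$

Hence $n=\Omega(\sqrt d)$. ∎
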